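# A counterexample to the Erdős–Simonovits four-cycle conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Simonovits conjectured that every $n$-vertex graph with $\mathrm{ex}(n,C_4)+1$ edges contains at least $(1+o(1))\sqrt n$ four-cycles. The weakest form of the conjecture asks only for two four-cycles when $n$ is large. We disprove even this form. For almost all primes $q$ we show that
$$\mathrm{ex}(q^2+q+2,C_4)=\tfrac12q(q+1)^2+2,$$
and that some graph with one more edge contains exactly one four-cycle. The main tool is a structure theorem, valid for all large integers $q$, for $C_4$-free graphs with $q^2+q+O(1)$ vertices and at least $\frac12q(q+1)^2-O(q)$ edges.

## 1. Introduction

Let $h(n)$ be the least number of four-cycles in an $n$-vertex graph with $\mathrm{ex}(n,C_4)+1$ edges. In analogy with Rademacher's theorem on triangles, Erdős and Simonovits [7] conjectured that $h(n)\ge(1+o(1))\sqrt n$. Erdős repeatedly posed weaker forms: that $h(n)\ge c\sqrt n$ for some $c>0$, and that $h(n)\ge2$ for all large $n$. See [4, Conjecture 42] and the introduction of [12].

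### Previous results

Put
$$n_q=q^2+q+1,\qquad e_q=\tfrac12q(q+1)^2 .$$
An *orthogonal polarity graph of order $q$* is the graph of a polarity with exactly $q+1$ absolute points in a projective plane of order $q$. It is $C_4$-free, has $n_q$ vertices and $e_q$ edges, and exists for every prime power $q$ [2, 6].

* Füredi [9, 10] proved that $\mathrm{ex}(n_q,C_4)=e_q$ for prime powers $q\ge14$. Firke, Kosek, Nash and Williford [8] proved that $\mathrm{ex}(n_q-1,C_4)=e_q-q$ when $q$ is a power of $2$.
* Ma and Yang [13] gave upper bounds near $n_q$. In particular, $\mathrm{ex}(n_q+1,C_4)\le e_q+q+1$ for large $q$.
* Nagy [14] studied supersaturation in $K_{n,n}$. For $n=n_q$ with $q$ a prime power, he determined the least number of four-cycles when the number of edges exceeds the Zarankiewicz number by at most $n$. He proposed the host $K_n$ as a further direction.
* He, Ma and Yang [11] proved that $h(n_q)=q-1$ for $q=2^k$, $k\ge40$, confirming the conjecture along this sequence. In [12] they showed that, for large even $q$, every $C_4$-free graph with $n_q$ vertices and at least $e_q-(\frac12-\varepsilon)q$ edges lies in a polarity graph.
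* Qiao and Zhan [15] found that $h(n)=1$ for $6\le n\le11$.

### New results

Call a prime power $q$ *admissible* if none of $q-2,q-1,q,q+1,q+2$ is a perfect square. Only $O(\sqrt x)$ integers up to $x$ lie within distance $2$ of a square, so almost all primes are admissible. So is $2^k$ for every odd $k\ge5$.

**Theorem 1.** *For every sufficiently large admissible prime power $q$,*
$$\mathrm{ex}(q^2+q+2,C_4)=\tfrac12q(q+1)^2+2\qquad\text{and}\qquad h(q^2+q+2)=1 .$$
*In particular, all three forms of the Erdős–Simonovits conjecture are false.*

The construction is simple. In an orthogonal polarity graph, take an absolute point $a$ and two of its neighbours $x,y$. The polar lines of $a$ and $x$ meet in $a$ itself, so $a$ and $x$ have no common neighbour in the graph. The same holds for $a$ and $y$. The only common neighbour of $x$ and $y$ is $a$.

Add a vertex $z$ joined to $a$ and $x$. The result is $C_4$-free and has $e_q+2$ edges. Adding the edge $zy$ creates exactly one four-cycle, namely $zxay$. So Theorem 1 reduces to the upper bound $\mathrm{ex}(n_q+1,C_4)\le e_q+2$.

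We derive this bound from a general structure theorem. A *looped graph* is given by a symmetric $0/1$ matrix. A vertex with a loop is its own neighbour, and the loop contributes $1$ to its degree. A looped graph is *linear* if any two distinct vertices have at most one common neighbour. A simple graph is linear exactly when it is $C_4$-free.

**Theorem 2 (completion).** *For every $C$ there is $C'$ such that the following holds for all sufficiently large integers $q$. Let $G$ be a $C_4$-free graph on $n$ vertices with $|n-n_q|\le C$ and $e(G)\ge e_q-Cq$. Then there is a set $H$ of at most $C'$ vertices such that $G-H$ is a subgraph of a $(q+1)$-regular linear looped graph on $n_q+\rho$ vertices, where $0\le\rho\le C'$.*

Theorem 2 also gives a sharp stability theorem. It shows that the conjectured behaviour of $h$ does hold at $n_q$ and just below it.

**Theorem 3.** *Fix an integer $t\ge0$ and $\varepsilon>0$. Let $q$ be a sufficiently large admissible prime power, and let $n=n_q-t$.*

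*(i) Every $n$-vertex $C_4$-free graph with at least $e_q-(t+1-\varepsilon)q$ edges is a subgraph of an orthogonal polarity graph of order $q$. In particular, $\mathrm{ex}(q^2+q,C_4)=e_q-q$.*

*(ii) $h(n)=(1+o(1))\sqrt n$ as $q\to\infty$.*

The corresponding results of [8, 11, 12] require $q$ to be even. For $t=0$, part (i) doubles the stability range of [12]. The new range is asymptotically best possible, by an example in [12] with $e_q-q+1$ edges.

### Method and credits

Following Füredi [9, 10], we measure degrees by their deficiency from $q+1$. We use the fact that the adjacency matrix almost commutes with the matrix recording pairs with no common neighbour. This locates the missing edges. The missing vertices then appear as large cliques of such pairs, an idea familiar from Bruck's completion theorem for nets [3].

Once the graph is regular, we use an eigenvalue argument in the tradition of the friendship theorem [6], the Bose–Connor theorem [1] and work on graphs of small defect [5]. Apart from the existence of polarity graphs, the only results we import are two textbook facts about cyclotomic fields.

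## 2. Notation and three identities

Throughout, $q$ is sufficiently large. The constants implicit in the conclusion of a lemma depend only on those implicit in its hypotheses. The symbol $e(\cdot)$ counts only edges that are not loops.

Let $G$ be a looped graph with vertex set $V$ and matrix $A$, where $|V|=n=n_q+r$. Let $J$ be the all-ones matrix, and define
$$f(v)=q+1-d(v),\qquad s=\sum_v f(v),\qquad E=J+qI-A^2,\qquad T=AE .$$
We call $f(v)$ the *deficiency* of $v$, and write $Af(v)=\sum_{u\in N(v)}f(u)$. Note that
$$E_{vv}=f(v),\qquad E_{uv}=1-|N(u)\cap N(v)|\quad(u\ne v).$$

For every looped graph, linear or not,
$$E\mathbf 1=r\mathbf 1+(q+1)f+Af, \tag{1}$$
$$T_{uw}+f(u)=T_{wu}+f(w), \tag{2}$$
$$(AEA)_{wx}+(E^2)_{wx}=qE_{wx}+r+Af(w)+Af(x)+f(w)f(x). \tag{3}$$
Identity (1) follows from $A\mathbf 1=(q+1)\mathbf 1-f$. Identity (2) says that $AE-EA=AJ-JA=\mathbf 1f^{\mathsf T}-f\mathbf 1^{\mathsf T}$. For (3), expand
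$$AEA=E(J+qI-E)+(\mathbf 1f^{\mathsf T}-f\mathbf 1^{\mathsf T})A$$
and use (1).

If $G$ is linear, let $D$ be the simple graph on $V$ joining two distinct vertices when they have no common neighbour in $G$. Write $D(v)$ for its neighbourhoods. By (1),
$$0\le|D(v)|=r+qf(v)+Af(v). \tag{4}$$

**Lemma 4.** *Give a finite set nonnegative weights with total at most $W$. Consider a family of subsets, each of weight at least $a>0$, whose pairwise intersections have weight at most $b$. If $a^2\ge2Wb$, the family has at most $2W/a$ members.*

*Proof.* Otherwise take $k=\lfloor2W/a\rfloor+1$ members. Then $(k-1)b\le a$, so their union has weight at least $ka-\binom k2b\ge ka/2>W$. ∎

## 3. Proof of the completion theorem

Call a looped graph *dense* if it is linear, $|r|=O(1)$ and $s\le O(q)$. Call it *clean* if, in addition, every vertex satisfies
$$0\le f(v)\le q/50,\qquad Af(v)\le q/50 .$$

### 3.1 Cleaning

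**Lemma 5.** *A dense looped graph has maximum degree $O(q)$. By deleting $O(1)$ vertices it can be made clean, with $Af\le q/100$ everywhere.*

*Proof.* Summing (4) over all vertices gives $0\le rn+(2q+1)s-\|f\|_2^2$. So $\|f\|_2=O(q)$, and the maximum degree $\Delta$ is $O(q)$.

We next bound $\|f\|_1$. Let $x(v)=\max(-f(v),0)$ and $m=\sum_vx(v)$. Since $x$ is integer-valued, $m\le\|x\|_2^2$. The mean $c$ of the entries of $Ax$ satisfies $(q+2)m/n\le c\le\Delta m/n$. Hence $nc^2\ge m^2$ and $cs\le O(m)$. Linearity gives $\|Ax\|_2^2\le m^2+\Delta\|x\|_2^2$, so
$$\|Ax-c\mathbf 1\|_2^2=\|Ax\|_2^2-nc^2\le\Delta\|x\|_2^2 .$$
Multiplying (4) by $x(v)$ and summing, we get
$$q\|x\|_2^2\le rm+cs+\langle Ax-c\mathbf 1,f\rangle\le O(\|x\|_2^2)+O(q^{3/2}\|x\|_2).$$
Thus $m\le\|x\|_2^2=O(q)$, and $\|f\|_1=s+2m\le Mq$ for some constant $M>0$.

Put $\gamma=1/300$ and $L=\{u:|f(u)|>\gamma^2q/(2M)\}$, so $|L|=O(1)$. Let $H$ consist of the vertices $v$ with at least one of the following properties:

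* $|f(v)|>\gamma q$;
* $v$ has at least two neighbours in $L$;
* $\sum_{u\in N(v)\setminus L}|f(u)|\ge\gamma q$.

At most $M/\gamma$ vertices have the first property, and at most $\binom{|L|}2$ have the second. By Lemma 4, at most $2M/\gamma$ have the third. So $|H|=O(1)$, and $G-H$ is dense.

Use primes for the parameters of $G-H$. For $v\notin H$ we have $f'(v)=f(v)+|N(v)\cap H|\le\gamma q+|H|$, and
$$A'f'(v)\le\sum_{u\in N(v)\setminus H}|f(u)|+\sum_{w\in H}|N(v)\cap N(w)|\le2\gamma q+|H|\le q/100 .$$
Finally, (4) gives $qf'(v)\ge-q/100-O(1)$. As $f'(v)$ is an integer, $f'(v)\ge0$. ∎

### 3.2 Locating the missing edges

Let $G$ be clean. Then $E$ and $T$ have nonnegative entries. Put
$$S=\{v:f(v)>0\},\qquad U=V\setminus S,\qquad g(v)=f(v)+|N(v)\cap S| ,$$
and write $N_U(v)=N(v)\cap U$. We have $|S|=O(q)$, $g(v)\le0.04q$ and
$$|N_U(v)|=q+1-g(v)\ge0.96q .$$
For $x\in U$ and $w\in V$, identity (3) gives
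$$\sum_{u\in N(x)}T_{wu}=(AEA)_{wx}\le qE_{wx}+r+Af(w)+Af(x)\le qE_{wx}+0.05q. \tag{5}$$

Define a $0/1$ matrix $X$ by
$$X_{uw}=1\iff T_{uw}+f(u)\ge q/2,$$
allowing $u=w$. It is symmetric by (2). Write $X(w)=\{u:X_{uw}=1\}$. The entries of $X$ are our candidates for the missing edges and loops.

**Lemma 6.** *Let $G$ be clean.*

*(a) If $X_{uw}=1$, then $u,w\in S$, $A_{uw}=0$ and $T_{uw},T_{wu}\ge0.96q$. Moreover, $(AX)_{xw}\le E_{xw}$ for all $x\in U$ and $w\in V$.*

*(b) For every $v$ we have $\sum_{x\in N(v)}(Af(x)-f(v))\le s$. All but at most $q/10$ neighbours $x$ of $v$ satisfy $Af(x)\le f(v)+O(1)$.*

*(c) For every $w$ there is a set $Y_w\supseteq X(w)$ of size at most $f(w)+O(1)$ such that each vertex of $D(w)\cap U$ has a neighbour in $Y_w$.*

*(d) For every $w$ we have $|X(w)|=f(w)+O(1)$.*

*Proof.* (a) Suppose $X_{uw}=1$. Then $T_{wu}\ge0.48q$, so (5) forces $E_{wx}>0$ for every $x\in N_U(u)$. Since $E_{xx}=0$ for $x\in U$, this means $N_U(u)\subseteq D(w)$. It follows that $T_{uw}\ge0.96q$, and that $w\in S$ by (4). Also $A_{uw}=0$, since otherwise $u$ would be a common neighbour of $w$ and any $x\in N_U(u)$. By symmetry, $T_{wu}\ge0.96q$ and $u\in S$.

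Now (5) gives $0.96\,(AX)_{xw}\le E_{xw}+0.05$ for all $x\in U$ and $w\in V$. As $E_{xw}\in\{0,1\}$, we get $(AX)_{xw}\le E_{xw}$.

(b) The sum equals $\sum_{y\ne v}|N(v)\cap N(y)|f(y)\le s$. Its terms are nonnegative, so at most $q/10$ of them exceed $10s/q=O(1)$.

(c) By (b), choose $x\in N_U(w)$ with $Af(x)\le f(w)+O(1)$, and put $Y_w=D(x)$. The size bound follows from (4), and $X(w)\subseteq Y_w$ follows from (a). If $z\in D(w)\cap U$, then (2) gives
$$|N(z)\cap D(x)|=T_{zx}=T_{xz}\ge A_{xw}E_{wz}=1 .$$

(d) Let $j=|X(w)|$. By (c), $j\le f(w)+O(1)$, and in particular $j=O(q)$. For $y\notin X(w)$ we have $|N(y)\cap D(w)|\le T_{yw}<q/2$. By (4), (c) and $|S|=O(q)$,
$$qf(w)-O(q)\le|D(w)\cap U|\le(q+1)j+\frac q2\bigl(f(w)-j+O(1)\bigr).$$
Rearranging gives $f(w)-j\le O(1)$. ∎

### 3.3 Adding the missing edges

We add all the candidates at once, and show that every resulting failure of linearity involves one of boundedly many vertices.

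**Lemma 7.** *Let $G$ be clean, and let $\tilde G$ be the looped graph with matrix $\tilde A=A+X$. There is a set $H$ of $O(1)$ vertices such that $\tilde G-H$ is dense and all its deficiencies are $O(1)$.*

*Proof.* Use tildes for the parameters of $\tilde G$. By Lemma 6, $\tilde A$ is a $0/1$ matrix, $\tilde f$ vanishes on $U$, and $|\tilde f|\le K$ for some constant $K\ge1$. Clearly $\tilde E\le E$ entrywise. The rows of $X$ indexed by $U$ vanish, so
$$\tilde E_{xw}=E_{xw}-(AX)_{xw}\ge0\qquad(x\in U,\ w\in V). \tag{6}$$
Let $P(w)=\sum_v\max(\tilde E_{vw},0)$.

*Step 1: bounds on $P(w)$.* By (6), $P(w)\le(E\mathbf 1)(w)-\sum_{u\in X(w)}|N_U(u)|$. Using (1), this becomes
$$P(w)\le r+(q+1)\tilde f(w)+Af(w)+\sum_{u\in X(w)}g(u). \tag{7}$$

We also have $P(w)=O(q)$. Indeed, the vertices of $S$ contribute $O(q)$. If $z\in U$ contributes, then $z\in D(w)$ and $z$ has no neighbour in $X(w)$. So $z$ has a neighbour in $Y_w\setminus X(w)$, a set of size $O(1)$. There are $O(q)$ such vertices $z$.

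For a lower bound, let $x\in U$. Applying (2) to $\tilde G$ and using (6), we get
$$\sum_{v\in N(x)}\tilde E_{vw}=\tilde T_{xw}=\tilde T_{wx}+\tilde f(w)\ge\tilde f(w).$$
Fix $y\in V$ and sum this over $x\in N_U(y)$. Since $G$ is linear, each $v\ne y$ occurs at most once on the left. Hence
$$P(w)\ge|N_U(y)|\,\bigl(\tilde f(w)-\tilde E_{yw}\bigr)\qquad(y,w\in V). \tag{8}$$
As $P(w)=O(q)$, every entry of $\tilde E$ is at least $-O(1)$. In particular, $|X(u)\cap X(u')|=O(1)$ for $u\ne u'$.

*Step 2: the set $H$.* For $\tau\ge q^{0.9}$, only $O(q/\tau)$ vertices have $g(v)>\tau$. Indeed, at most $2s/\tau$ vertices have $f(v)>\tau/2$, and by Lemma 4 at most $4|S|/\tau$ have more than $\tau/2$ neighbours in $S$. Therefore
$$H=\{v:g(v)>q/(10K)\}$$
has size $O(1)$.

Call $w$ *good* if $P(w)\le(\tilde f(w)+\frac12)q$. We claim that
$$\tilde E_{yw}\ge0\quad\text{whenever $w$ is good and $y\notin H$.} \tag{9}$$
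For $y\notin H$, the number $|N_U(y)|$ differs from $q$ by at most $q/(10K)$. Also $|\tilde f(w)+1|\le2K$. So if $\tilde E_{yw}\le-1$, then (8) gives $P(w)\ge(\tilde f(w)+1)q-q/5$, and $w$ is not good.

*Step 3: all but $o(q)$ vertices are good.* Let $L=\{u:g(u)>q^{0.9}\}$, so $|L|=O(q^{0.1})$. By the end of Step 1, only $O(q^{0.2})$ vertices $w$ have $|X(w)\cap L|\ge2$. Since $\sum_w|X(w)|\le s+K|S|=O(q)$, only $O(q^{0.95})$ vertices have $|X(w)|>q^{0.05}$. For every other $w$, (7) gives
$$P(w)\le q\tilde f(w)+O(1)+0.02q+0.04q+q^{0.95},$$
so $w$ is good.

*Step 4: every $w\notin H$ is good.* By (9) and symmetry, $\tilde E_{vw}<0$ is possible only when $v$ is not good. By Steps 1 and 3, the negative entries in column $w$ therefore have total absolute value $o(q)$.

In $\tilde G$, the vertex $w$ has $g(w)-\tilde f(w)$ neighbours in $S$. Hence $\tilde A\tilde f(w)\le K(g(w)+K)\le q/10+O(1)$. Identity (1) for $\tilde G$ now gives
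$$P(w)\le q\tilde f(w)+q/10+o(q),$$
so $w$ is good.

By (9) and Step 4, $\tilde E_{yw}\ge0$ for all $y,w\notin H$. Thus $\tilde G-H$ is linear. Its deficiencies have absolute value at most $K+|H|$, and their sum is at most $K|S|+|H|(q+1+K)=O(q)$. ∎

### 3.4 Locating the missing vertices

Call a clean looped graph *saturated* if adding any new edge or loop with all its ends in $S$ destroys linearity.

**Lemma 8.** *Let $G$ be clean and saturated, with all deficiencies $O(1)$. Then $D[S]$ has a family of $O(1)$ cliques, each of size $q+O(1)$, such that any two share at most one vertex and each $w\in S$ lies in exactly $f(w)$ of them.*

*Proof.* *Step 1: $X=0$.* As $f$ is bounded, (3) gives
$$(AEA)_{wx}\le qE_{wx}+0.05q\qquad\text{for all }w,x\in V. \tag{10}$$
Suppose $X_{uw}=1$. Then $A_{uw}=0$, and $(AEA)_{wx}\ge T_{wu}\ge0.96q$ for every $x\in N(u)$. So (10) gives $N(u)\subseteq D(w)$. Likewise $N(w)\subseteq D(u)$.

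Adding $uw$ therefore gives new common neighbours only to pairs that had none. A pair gains two common neighbours only if $u\ne w$, the pair is $\{u,w\}$, and both $u$ and $w$ have loops. In that case
$$(AEA)_{uw}=\sum_{x\in N(u),\,y\in N(w)}E_{xy}\ge d(u)+d(w)-1,$$
by counting the terms with $x=u$ or $y=w$. This contradicts (10). So adding $uw$ preserves linearity, contrary to saturation.

*Step 2: degrees in $D[S]$.* Let $u,w\in V$. By Step 1, $\sum_{x\in N(u)}E_{xw}=T_{uw}<q/2$. By Lemma 6(b), at least $0.86q$ vertices $x\in N_U(u)$ have $Af(x)=O(1)$. One of them has $E_{xw}=0$, and then (5) gives $T_{wu}\le Af(w)+O(1)$. By (2), also $T_{uw}\le Af(w)+O(1)$.

Lemma 6(c) now gives $|D(w)\cap U|\le\sum_{u\in Y_w}T_{uw}=O(Af(w)+1)$. By (4),
$$|D(w)\cap S|=qf(w)+O(Af(w)+1). \tag{11}$$

*Step 3: $Af$ is bounded.* Fix $v$ with $m=|N(v)\cap S|>0$. By Lemma 6(b), $\sum_{w\in N(v)}Af(w)=O(q)$. So at least $m/2$ vertices $w\in N(v)\cap S$ have $Af(w)=O(q/m)$. Any two of them, $w$ and $w'$, have $E_{ww'}=0$, so (3) gives
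$$|D(w)\cap D(w')|\le(E^2)_{ww'}=O(q/m).$$
If $m$ exceeds a sufficiently large constant, their sets $D(w)\cap S$ have size at least $q/2$ by (11), and Lemma 4 applies to these sets. It gives $m/2\le4|S|/q$. Thus $m=O(1)$ in all cases, and $Af(v)=O(1)$.

*Step 4: the cliques.* In this step, adjacency refers to $D[S]$. By (11), each $w\in S$ has degree $qf(w)+O(1)$. By (3), there is a constant $c$ such that two nonadjacent vertices have at most $c$ common neighbours, and two adjacent vertices have at most $q+c$.

Let $Z$ be an independent set of maximum size. Lemma 4, applied to the neighbourhoods of its members, gives $|Z|=O(1)$. For $i\in Z$, take $i$ together with all vertices whose only neighbour in $Z$ is $i$. This set is a clique, since otherwise we could replace $i$ by two vertices and enlarge $Z$. Extend it to a maximal clique $Q_i$.

Only $O(1)$ vertices have two or more neighbours in $Z$. So the cliques $Q_i$ cover all but $O(1)$ vertices of $S$, and $|Q_i|\ge q-O(1)$. The bound for adjacent pairs gives $|Q_i|\le q+c+2$.

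For $i\ne j$, the set $Q_i\cap Q_j$ consists of common neighbours of $i$ and $j$, so it has size at most $c$. Two vertices in $Q_i\cap Q_j$ would then have at least $2q-O(1)$ common neighbours. Hence $|Q_i\cap Q_j|\le1$.

A vertex outside $Q_i$ is nonadjacent to some member of $Q_i$, by maximality, so it has at most $c$ neighbours in $Q_i$. Therefore a vertex $w$ lying in exactly $k$ of the cliques has degree $kq+O(1)$. This forces $k=f(w)$. ∎

### 3.5 Proof of Theorem 2

The graph $G$ is dense, since $s=n(q+1)-2e(G)\le O(q)$. Apply Lemma 5, then Lemma 7, then Lemma 5 again. This deletes $O(1)$ vertices and adds some edges and loops. The result is clean, with bounded deficiencies and $Af\le q/100$.

Now add edges and loops between vertices of positive deficiency, one at a time, for as long as linearity can be preserved. Deficiencies stay nonnegative. Each vertex gains $O(1)$ neighbours, so $Af$ increases by at most $O(1)$. The resulting graph is clean and saturated.

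For each clique $Q$ given by Lemma 8, add a new vertex with neighbourhood $Q$. The graph remains linear:

* Two new vertices have at most one common neighbour, since two cliques share at most one vertex.
* A new and an old vertex have at most one common neighbour, since no two vertices of $Q$ had a common neighbour.
* Two old vertices lie together in at most one clique, and if they do, they had no common neighbour before.

All old vertices now have degree $q+1$, and the $O(1)$ new vertices have degree $q+O(1)$. Thus $\|f\|_1=O(1)$, and (4) gives $f\ge0$. So the graph is clean.

Saturate it once more. Now $|S|=O(1)$, so $S$ contains no clique of size $q+O(1)$, and Lemma 8 forces $S=\varnothing$. The final graph is $(q+1)$-regular and linear. It has $n_q+\rho$ vertices with $\rho=O(1)$, and $\rho\ge0$ by (4). ∎

## 4. Regular graphs with $\rho\le2$

We use two standard facts [16, Propositions 2.3 and 2.16]. If $\zeta$ is a root of unity, then $\mathbb Z[\zeta+\zeta^{-1}]$ is the ring of integers of $\mathbb Q(\zeta+\zeta^{-1})$. If $\xi$ is a root of unity of odd order, then $2$ is unramified in $\mathbb Q(\xi)$.

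**Lemma 9.** *Let $q$ be an admissible prime power, let $\zeta$ be a root of unity, and put $\mu=\zeta+\zeta^{-1}$. Then $q-\mu$ is not a square in $\mathbb Q(\mu)$.*

*Proof.* Suppose $\theta^2=q-\mu$ with $\theta\in\mathbb Q(\mu)$. Then $\theta$ lies in $R=\mathbb Z[\mu]$. If $\mu$ is rational, then $\mu\in\{0,\pm1,\pm2\}$, contradicting admissibility. So the minimal polynomial $\psi$ of $\mu$ has degree $d\ge2$. Let $m$ be the order of $\zeta$.

*Case $4\mid m$.* Here $-\zeta$ also has order $m$, so $-\mu$ is conjugate to $\mu$. As $\psi(0)\ne0$, the polynomial $\psi$ is even. Write $\theta=p(\mu)$ with $p\in\mathbb Z[x]$. Then $p(x)^2-q+x=\psi(x)k(x)$ for some $k\in\mathbb Z[x]$. Differentiating modulo $2$ gives $1=\psi k'$ in $\mathbb F_2[x]$. This is impossible, since $\psi$ is monic of positive degree.

*Case $4\nmid m$.* Choose $\sigma\in\{1,-1\}$ so that $\sigma\zeta$ has odd order. Then $\sigma\zeta=\xi^2$ for some power $\xi$ of $\sigma\zeta$. Put $\nu=\xi+\xi^{-1}\in R$. We have $\mu=\sigma(\nu^2-2)$, so $R=\mathbb Z[\nu]$, with $\mathbb Z$-basis $1,\nu,\dots,\nu^{d-1}$.

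Modulo $2R$ we have $\theta^2\equiv q+\nu^2\equiv(q+\nu)^2$. Since $2$ is unramified, $R/2R$ has no nonzero nilpotents, and so $\theta\equiv q+\nu\pmod{2R}$. Squaring gives $\theta^2\equiv(q+\nu)^2\pmod{4R}$, that is,
$$(1+\sigma)\nu^2+2q\nu+q^2-q-2\sigma\in4R .$$

If $\sigma=-1$, comparing coefficients gives $q\equiv2\pmod4$. The only such prime power is $2$, which is not admissible.

If $\sigma=1$, the coefficient of $\nu^2$ rules out $d\ge3$. So $d=2$, and as $m$ is odd, $m=5$. The norm of $q-\mu$ is then $q^2+q-1$. This lies strictly between $q^2$ and $(q+1)^2$, so it is not a square. ∎

**Lemma 10.** *Let $q$ be an admissible prime power, and let $\Gamma$ be a $(q+1)$-regular linear looped graph on $n_q+\rho$ vertices. Then one of the following holds.*

*(i) $\rho=0$, $e(\Gamma)=e_q$, and $\Gamma$ without its loops is an orthogonal polarity graph.*

*(ii) $\rho\ge2$ and $e(\Gamma)\le e_q+(q+1)\min\{\rho-1,\frac{\rho+1}2\}$.*

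*Proof.* If $\Gamma$ has $\ell$ loops, then
$$e(\Gamma)=e_q+\tfrac12\bigl((\rho+1)(q+1)-\ell\bigr). \tag{12}$$
This gives (ii) when $\rho\ge3$.

Let $\rho\le2$. By (4), $E$ is the adjacency matrix of a $\rho$-regular simple graph: an empty graph, a perfect matching or a union of cycles. So each of its eigenvalues has the form $\mu=\zeta+\zeta^{-1}$ with $\zeta$ a root of unity.

On $\mathbf 1^\perp$ we have $A^2=qI-E$. By Lemma 9, each eigenvalue $\theta$ of $A$ on $\mathbf 1^\perp$ is nonzero and algebraically conjugate to $-\theta$. The characteristic polynomial of $A$ on this space is rational, so $\theta$ and $-\theta$ have equal multiplicity. Hence $\dim\mathbf 1^\perp=q^2+q+\rho$ is even, which excludes $\rho=1$. It also follows that $\ell=\operatorname{tr}A=q+1$.

For $\rho=2$, (12) now gives (ii). For $\rho=0$ we have $A^2=J+qI$, so $A$ is a symmetric incidence matrix of a projective plane. Its polarity has $\ell=q+1$ absolute points, which gives (i). ∎

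## 5. Restoring the deleted vertices

In this section $G$, $H$ and $\rho$ are as in Theorem 2, and $\Gamma$ is the regular looped graph containing $G_0=G-H$.

**Lemma 11.** *There is a map $\pi:V(G)\to V(\Gamma)$ that sends all but $O(q^{2/3})$ edges of $G$ injectively to non-loop edges of $\Gamma$. Consequently, if the image of $\pi$ omits $k$ vertices, then $k=O(1)$ and*
$$e(G)\le e(\Gamma)-kq+o(q). \tag{13}$$

*Proof.* Let $\pi$ be the identity on $V(G_0)$. Put $d_{G_0}(y)=0$ for $y\in V(\Gamma)\setminus V(G_0)$. By Lemma 5, $G$ has maximum degree $O(q)$, so $e(G_0)\ge e_q-O(q)$. Hence
$$\sum_{y\in V(\Gamma)}\bigl(q+1-d_{G_0}(y)\bigr)=O(q).$$

Fix $v\in H$. Let $Y=N_G(v)\setminus H$, $m=|Y|$ and $j_y=|N_\Gamma(y)\cap Y|$. Since $G$ is $C_4$-free, each $y$ has at most one $G_0$-neighbour in $Y$. Therefore
$$\sum_{y\in V(\Gamma)}\max(j_y-1,0)=O(q).$$
Choose $\pi(v)$ to be a vertex $y$ maximizing $j_y$, and let $j$ be the maximum.

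Each vertex of $\Gamma$ has a common neighbour with all but $\rho$ of the others. Counting pairs in $Y$ gives
$$m(m-1-\rho)\le\sum_yj_y(j_y-1)=O(jq).$$
Next count the pairs in $Y$ with exactly one member in $N_\Gamma(\pi(v))$. For $y\ne\pi(v)$, the set $N_\Gamma(y)$ meets $N_\Gamma(\pi(v))$ at most once, so it contains at most $\max(j_y-1,0)$ such pairs. Thus
$$(m-j)(j-\rho)\le O(q).$$
If $m\ge q^{2/3}$, the first inequality gives $j=\Omega(q^{1/3})$, and the second then gives $m-j=O(q^{2/3})$. If $m<q^{2/3}$, this last bound is trivial.

For each $v\in H$, discard the $m-j$ edges from $v$ to $Y\setminus N_\Gamma(\pi(v))$. Let $H^+=H\cup(\pi(H)\cap V(G_0))$. Discard also the edges inside $H^+$, and the edges from $H^+$ to vertices with at least two neighbours in $H^+$. As $G$ is $C_4$-free, these are only $O(1)$ further edges.

A remaining edge that avoids $H^+$ is fixed by $\pi$ and avoids $\pi(H)$. Any other remaining edge has the form $vx$ with $v\in H^+$ and $x\notin H^+$. It maps to the edge $\pi(v)x$ of $\Gamma$, where $\pi(v)\in\pi(H)$ and $x\notin\pi(H)$, and $x$ determines $v$. So $\pi$ is injective on the remaining edges.

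Finally, $k\le|V(\Gamma)\setminus V(G_0)|=O(1)$, and the $k$ omitted vertices meet $kq+O(1)$ edges of $\Gamma$. This gives (13). ∎

**Lemma 12.** *Let $\Gamma$ be a $(q+1)$-regular linear looped graph on $n_q+\rho$ vertices, with $\rho=O(1)$, and let $W\subseteq V(\Gamma)$ omit $O(1)$ vertices.*

*(a) Any two distinct nonadjacent vertices $u,v\in W$ are joined in $\Gamma[W]$ by $q-O(1)$ internally disjoint paths of length three.*

*(b) Let $F$ be a $C_4$-free graph on $W$ with $o(q)$ edges outside $\Gamma$. Then $F\subseteq\Gamma$ or $e(F)\le e(\Gamma[W])-q+o(q)$.*

*Proof.* (a) All but at most $\rho$ vertices $x\in N_\Gamma(u)$ have a common neighbour $y$ with $v$. Here $y\ne u$, so by linearity different $x$ give different $y$. Discard the $O(1)$ walks $uxyv$ in which $x$ or $y$ lies outside $W$, in $\{u,v\}$, or in $N_\Gamma(u)\cap N_\Gamma(v)$. The remaining walks are internally disjoint paths.

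(b) If $uv$ is an edge of $F$ outside $\Gamma$, then $F$ omits an edge from each path in (a). ∎

## 6. Proofs of Theorems 1 and 3

### Proof of Theorem 1

By the construction in Section 1, it suffices to rule out a $C_4$-free graph $G$ with $n_q+1$ vertices and $e(G)\ge e_q+3$. Given such a graph, take $\Gamma$, $\rho$, $\pi$ and $k$ from Theorem 2 and Lemma 11. Counting vertices gives $k\ge\rho-1$, with equality exactly when $\pi$ is injective. By Lemma 10, $\rho\ne1$.

**Case 1: $\rho\ge2$.** Lemma 10 and (13) give $k\le\min\{\rho-1,\frac{\rho+1}2\}$. Hence $k=\rho-1\in\{1,2\}$, and $\pi$ identifies $V(G)$ with a set $W\subseteq V(\Gamma)$.

A vertex of $\Gamma$ lies on $q$ non-loop edges if it has a loop, and on $q+1$ otherwise. By linearity, two distinct adjacent vertices cannot both have loops. So deleting $k\le2$ vertices removes at least $kq$ non-loop edges, and
$$e(\Gamma[W])\le e_q+k(q+1)-kq\le e_q+2<e(G).$$
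This contradicts both alternatives of Lemma 12(b).

**Case 2: $\rho=0$.** Now $e(\Gamma)=e_q$, so (13) gives $k=0$. Thus $\pi$ is surjective, and exactly two vertices of $G$ have the same image. By Lemma 11, their degrees sum to at most $q+o(q)$. Let $z$ be one of them with degree $m\le q/2+o(q)$.

Use $\pi$ to regard $F=G-z$ as a graph on $V(\Gamma)$. Since $e(F)\ge e_q-q/2-o(q)$, Lemma 12(b) gives $F\subseteq\Gamma$. Call a non-loop edge of $\Gamma$ *missing* if it is not in $F$, and let $b$ be the number of missing edges. Then $e(G)=e_q-b+m$, so
$$b\le m-3 .$$
We obtain a contradiction by showing that $b\ge m-2$.

Let $Y=N_G(z)$. As $G$ is $C_4$-free, every vertex of $F$ has at most one $F$-neighbour in $Y$. Choose $a\in Y$ lying on the least number $\delta$ of missing edges. Then $\delta m\le2b<2m$, so $\delta\le1$. The set
$$B=Y\setminus\bigl(N_\Gamma(a)\cup\{a\}\bigr)$$
has at least $m-2-\delta$ elements.

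For $y\in B$, let $c(y)$ be the common neighbour of $a$ and $y$ in $\Gamma$, which exists because $\rho=0$. Then $c(y)\in N_\Gamma(a)\setminus\{a\}$. So each edge $yc(y)$ avoids $a$ and has $y$ as its only vertex in $B$. In particular, these edges are distinct and are not loops. If they are all missing, then $b\ge|B|+\delta\ge m-2$.

Otherwise, some $y_0c(y_0)$ is an edge of $F$. Since $c(y_0)$ has only one $F$-neighbour in $Y$, the edge $ac(y_0)$ is missing. So $\delta=1$, and this is the only missing edge at $a$.

Any other $y\in B$ with $yc(y)$ in $F$ would likewise make $ac(y)$ missing. Then $c(y)=c(y_0)$ would have two $F$-neighbours in $Y$, which is impossible. So the $|B|-1$ edges $yc(y)$ with $y\ne y_0$ are all missing.

By the choice of $a$, the vertex $y_0$ also lies on a missing edge. None of the missing edges counted so far contains $y_0$. Therefore
$$b\ge(|B|-1)+1+1\ge m-2 .$$
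This contradiction completes the proof. ∎

### Proof of Theorem 3

(i) Let $G$ be such a graph, and take $\Gamma$, $\rho$, $\pi$ and $k$ as before. Now $k\ge\rho+t$. If $\rho\ge2$, then Lemma 10 and (13) give $e(G)\le e_q-(t+1)q+o(q)$, a contradiction.

So $\rho=0$, and (13) forces $k=t$. Thus $\pi$ is injective, and its image $W$ satisfies $e(\Gamma[W])=e_q-tq+O(1)$. Lemma 12(b) gives $G\subseteq\Gamma$. The value of $\mathrm{ex}(q^2+q,C_4)$ follows because an orthogonal polarity graph has minimum degree $q$.

(ii) Deleting $t$ vertices from an orthogonal polarity graph shows that $\mathrm{ex}(n,C_4)\ge e_q-t(q+1)$. By (i), an extremal graph therefore has maximum degree at most $q+1$. As it is $C_4$-free, adding an edge to it creates at most $q+1$ four-cycles. So $h(n)\le q+1$.

For the lower bound, fix $0<\varepsilon<\frac12$. Suppose that $G$ has $n$ vertices, $\mathrm{ex}(n,C_4)+1$ edges and $c\le(1-2\varepsilon)q$ four-cycles. Delete an edge from each four-cycle. By (i), what remains lies in an orthogonal polarity graph $\Gamma$. Let $W=V(G)$.

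Suppose $G$ has $a$ edges outside $\Gamma$ and omits $b$ edges of $\Gamma[W]$. Then $a\le c$. Since $e(\Gamma[W])\le\mathrm{ex}(n,C_4)$, we also have $a\ge b+1\ge1$.

By Lemma 12(a), each of the $a$ edges lies on at least $q-O(1)-b$ four-cycles of $G$ whose other three edges are in $\Gamma$. These cycles are distinct. As $1\le a\le(1-2\varepsilon)q$, we get
$$c\ge a\bigl(q-O(1)-a\bigr)\ge q-O(1),$$
a contradiction. Hence $h(n)=(1+o(1))q=(1+o(1))\sqrt n$. ∎

## 7. Concluding remarks

For large admissible $q$, the function $h$ falls from $(1+o(1))\sqrt n$ at $n=q^2+q+1$ to $1$ at the next integer. Admissibility enters the proof only through Lemma 10, and we do not know whether Theorem 1 holds for all large prime powers. Our counterexamples occur on a sparse set of integers, so they leave open whether $h(n)\ge c\sqrt n$ holds for almost all $n$.
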